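\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}
\newcommand{\bydef}{\coloneqq}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\overline{#1}}
\newcommand{\ind}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}{Definition}

\begin{document}
\title[Hardness of counting colorings of bipartite graphs]{Hardness of sampling and counting for the antiferromagnetic Potts model on bipartite graphs and on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $q\ge3$ and $\Delta>q$ we prove that it is NP-hard to approximate the number of proper $q$-colorings of a \emph{bipartite} graph of maximum degree $\Delta$, even to within an exponential factor and even when the girth is large. The same holds for the antiferromagnetic Potts model with edge weight $B<1-q/\Delta$. This determines the complexity of approximately counting colorings of bipartite graphs, which was left open by Dyer, Goldberg, Greenhill and Jerrum. It also extends the hardness theorem of Galanis, \v{S}tefankovi\v{c} and Vigoda from even $q$ to all $q\ge3$, and from triangle-free graphs to bipartite graphs. As a consequence, approximate counting is NP-hard on induced subgraphs of $\Z^d$ when $d$ is large.

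Our reduction uses a first-order phase transition to build variables that are either ordered or disordered. The main new idea is a way to make two such variables repel in a bipartite graph. Weak fields on the two sides of the bipartition act on a signal by approximately inverse linear maps, and the commutators of these maps rotate the signal.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite graph, and for $\sigma\in[q]^{V(G)}$ let $m_G(\sigma)$ be the number of edges whose endpoints receive the same color. The \emph{$q$-state antiferromagnetic Potts model} with edge weight $B\in[0,1)$ is the probability distribution
\begin{equation}
\mu_G(\sigma)\bydef\frac{B^{m_G(\sigma)}}{Z_G},\qquad Z_G\bydef\sum_{\sigma\in[q]^{V(G)}}B^{m_G(\sigma)},
\end{equation}
where $0^0=1$. When $B=0$, the partition function $Z_G$ is the number of proper $q$-colorings of $G$.

We study the two standard computational problems for this model. A number $\hat Z$ is an \emph{$\eps$-relative approximation} to $Z_G$ if $|\log\hat Z-\log Z_G|\le\eps$. An FPRAS finds such a number with probability at least $3/4$ in time polynomial in $|V(G)|$ and $1/\eps$. An \emph{efficient sampling scheme} produces, within the same time bound, a coloring whose law is $\eps$-close to $\mu_G$ in total variation.

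A bipartite graph has an obvious proper coloring, so neither problem inherits any hardness from the decision problem. Our main result is that both are hard nevertheless, as soon as the uniform solution of the model on the $\Delta$-regular tree is unstable.

\begin{theorem}\label{thm:main}
Let $q\ge3$, $\Delta>q$, $0\le B<1-q/\Delta$ and $g\ge4$. There is $c>0$ such that it is NP-hard to compute a $c|V(G)|$-relative approximation to $Z_G$ for bipartite graphs $G$ of maximum degree at most $\Delta$ and girth greater than $g$. Unless $\mathrm{NP}=\mathrm{RP}$, there is neither an FPRAS nor an efficient sampling scheme for these graphs.
\end{theorem}

In particular, the theorem applies to proper $q$-colorings whenever $3\le q<\Delta$. This is close to optimal. Chen, Liu, Mani and Moitra~\cite{CLMM} showed that the Glauber dynamics for colorings mix rapidly on graphs of sufficiently large girth when $q\ge\Delta+3$.

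Section~\ref{sec:context} compares Theorem~\ref{thm:main} with earlier work, Section~\ref{sec:introZd} states our result for lattices, and Section~\ref{sec:overview} describes the proof.

\subsection{Context and motivation: computational phase transitions on bipartite graphs}\label{sec:context}

For the hard-core model on graphs of maximum degree $\Delta$, approximate counting passes from easy to NP-hard at the uniqueness threshold of the $\Delta$-regular tree~\cite{Weitz,Sly,SlySun}. For colorings the tree has a unique Gibbs measure exactly when $q\ge\Delta+1$~\cite{Jonasson}. For $B>0$ the threshold is expected to be $1-q/\Delta$, and this is known for large $\Delta$~\cite{BBBR}. The closest predecessor of Theorem~\ref{thm:main} is due to Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{GSV}. They proved hardness for $B<1-q/\Delta$ on triangle-free graphs when $q$ is even. Their proof identifies the dominant phases on a random regular bipartite graph, which is where the parity of $q$ enters. It then joins copies of this graph in a way that creates odd cycles.

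For bipartite inputs the known lower bounds have been of a different kind. Dyer, Goldberg, Greenhill and Jerrum~\cite{DGGJ} showed that approximately counting $q$-colorings of bipartite graphs is at least as hard as \#BIS, the problem of approximately counting independent sets in bipartite graphs. They left its exact status open. Goldberg and Jerrum showed that it is at least as hard as the ferromagnetic Potts model~\cite{GJtree}, which is itself \#BIS-hard~\cite{GJ}. These three problems have since been studied side by side, and polymer methods give efficient algorithms for all of them on random regular (bipartite) graphs in suitable regimes~\cite{JKP}. For the antiferromagnetic Potts model on random regular bipartite graphs, Li, Liu and Yang~\cite{LLY} give an efficient algorithm throughout the non-uniqueness regime.

Recently Liu and Yin~\cite{LY} found algorithms running in time $\exp(\widetilde O(n^{1/3}))$ for \#BIS on all $n$-vertex inputs, and for the ferromagnetic Potts model on all bounded-degree graphs. Theorem~\ref{thm:main} indicates that colorings do not belong in this company. By the theorem and the approximability of $\#\mathrm P$ with an NP oracle (see~\cite{DGGJ}), counting colorings of bipartite graphs is equivalent to \#SAT under approximation-preserving reductions. To our knowledge NP-hardness was not previously known for any $q$, even without a bound on the degree.

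\subsection{The antiferromagnetic Potts model on $\Z^d$}\label{sec:introZd}

Borgs, Chayes, Helmuth, Perkins and Tetali~\cite{BCHPT} showed that the phase transition of the large-$q$ ferromagnetic Potts model does not obstruct efficient algorithms on tori. Their algorithms also cover regions of $\Z^d$ with boundary conditions that match a stable phase. They asked about algorithmic uses of the contour methods of Peled and Spinka~\cite{PS} for proper colorings. Our second result shows that any such algorithm must restrict the region or the boundary condition.

Write $p_c(\Z^D)$ for the critical probability of Bernoulli bond percolation, and set
\begin{equation}\label{eq:theta}
\theta\bydef\frac{1-B}{q-1+B}\in\Big(0,\frac1{q-1}\Big].
\end{equation}
The condition $B<1-q/\Delta$ is equivalent to $(\Delta-1)\theta>1$.

\begin{theorem}\label{thm:lattice}
Let $q\ge3$ and $B\in[0,1)$, and suppose $\theta^2>p_c(\Z^{d-1})$. Then it is NP-hard to compute a $|V(G)|^{1/(d+2)}$-relative approximation to $Z_G$ for finite induced subgraphs $G$ of $\Z^d$.
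\end{theorem}

Since $p_c(\Z^D)\sim1/(2D)$~\cite{Kesten}, this covers proper colorings when $d\ge(\frac12+o(1))q^2$. There is an FPRAS when $q>11d/3$~\cite{Vigoda}, so colorings have a computational phase transition on subgraphs of the hypercubic lattices.

\subsection{Proof overview}\label{sec:overview}

As in~\cite{Sly,SlySun,GSV}, we use gadgets with many ports whose colors are nearly independent given a hidden phase. The phase is a vector $x$ that records the bias of a port. The obstacle is that every path between two ports on the same side of a bipartite graph has even length. Such a path contributes a factor $1+\eps\ip{x}{x'}$ with $\eps>0$, so it rewards the two phases for agreeing. A reduction needs some form of repulsion.

We obtain repulsion by attaching weak fields to the vertices of a long path. The fields come from an auxiliary gadget. A field $u$ transforms a small signal travelling along the path by approximately $I+L_u$ at a left vertex and $I-L_u$ at a right vertex, where $L_u$ is a symmetric matrix. Since both signs occur, we can approximate every element of the group generated by the matrices $e^{tL_u}$. If the phase of the auxiliary gadget takes at least three values, this group contains rotations, and the signal can be reversed.

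The fields also push the gadgets at the ends of the path toward order. To offset this we need gadgets that can be made disordered with arbitrarily high probability while retaining a fixed ordered phase. As in the work of Goldberg and Jerrum~\cite{GJ}, these come from a mean-field first-order transition.

The argument is organized as follows.
\begin{enumerate}
\item Section~\ref{sec:gadgets} defines the laws of phases that gadgets can realize, and gives rules for combining them.
\item Section~\ref{sec:LRO} shows that some nontrivial law is realizable when $(\Delta-1)\theta>1$. Our gadgets have constant size, so only their existence matters. A first moment calculation suffices, and we never identify the dominant phases.
\item Section~\ref{sec:select} turns an arbitrary nontrivial law into the two special laws that we need.
\item Section~\ref{sec:repel} constructs the repulsive interaction.
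\item Sections~\ref{sec:reduction} and~\ref{sec:lattice} prove Theorems~\ref{thm:main} and~\ref{thm:lattice}.
\end{enumerate}

\section{Gadgets, connectors, and networks}\label{sec:gadgets}

Until Section~\ref{sec:lattice} we fix $q,\Delta,B,g$ as in Theorem~\ref{thm:main}. Every bipartite graph comes with a left and a right side. A path is \emph{long} if its length exceeds $g$.

Vectors in $\R^q$ are multiplied coordinatewise, and $1$ also denotes the all-ones vector. Write $\av x\bydef q^{-1}\sum_cx_c$, $\ip xy\bydef\av{xy}$ and $|x|^2\bydef\ip xx$. Let
\[
V\bydef\{x\in\R^q:\av x=0\},\qquad \cX\bydef\{x\in V:x_c>-1\text{ for all }c\}.
\]
A point $x\in\cX$ encodes the distribution $(1+x)/q$ on colors. Permutations of the colors act irreducibly on $V$. We write $O(x)$ for the orbit of $x$ and $U_x$ for the uniform law on $O(x)$.

Two vectors $x,y$ are \emph{similarly ordered} if $(x_c-x_{c'})(y_c-y_{c'})\ge0$ for all $c,c'$. By the rearrangement inequality, the pairs in $O(x)\times O(y)$ of largest inner product are exactly the similarly ordered ones. They form a single orbit under simultaneous permutations.

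The weight of an edge is $(q-1+B)/q$ times
\begin{equation}\label{eq:kernel}
\kappa_\theta(c,c')\bydef1-\theta(q\ind_{c=c'}-1).
\end{equation}
It is therefore equivalent to approximate $\tilde Z_G\bydef\E\prod_{uv\in E(G)}\kappa_\theta(\sigma_u,\sigma_v)$, where $\sigma$ is uniform on $[q]^{V(G)}$. We repeatedly use the identity
\begin{equation}\label{eq:edge}
\frac1q\sum_{c'}\kappa_\theta(c,c')(1+x_{c'})=1-\theta x_c,\qquad x\in V.
\end{equation}

\begin{defn}
A \emph{gadget} is a finite bipartite graph of maximum degree at most $\Delta$ and girth greater than $g$, together with a list of distinct left vertices of degree less than $\Delta$, called \emph{ports}. Let $\cP_k$ be the closure of the set of joint laws, under the Potts model, of the port colors of gadgets with $k$ ports.

A compactly supported probability measure $\nu$ on $\cX$ is \emph{realizable} if for every $k$ the law
\[
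\nu^{(k)}(c_1,\dots,c_k)\bydef\int\prod_{i=1}^k\frac{1+x_{c_i}}q\,d\nu(x)
\]
belongs to $\cP_k$.
\end{defn}

Realizable laws are invariant under permutations of the colors. A weak limit of realizable laws supported in a common compact subset of $\cX$ is realizable. Since $\nu^{(k)}$ is strictly positive, for realizable $\nu$ and any $\eta>0$ there is a gadget whose port law is pointwise within a factor $e^{\pm\eta}$ of $\nu^{(k)}$.

\begin{defn}
A \emph{connector} is a tree $T$ of maximum degree at most three whose leaves $v_1,\dots,v_j$ lie on the left and are at pairwise distance greater than $g$. Its \emph{factor} is the positive function on $\cX^j$ given by
\[
f_T(x_1,\dots,x_j)\bydef\E\prod_{uv\in E(T)}\kappa_\theta(\sigma_u,\sigma_v)\prod_{i=1}^j(1+x_i)_{\sigma_{v_i}}.
\]
A \emph{network} consists of \emph{spins} $x_1,\dots,x_m$ with realizable laws $\nu_1,\dots,\nu_m$, and finitely many connectors, each leaf of which is assigned to a spin. Several leaves may be assigned to the same spin. The \emph{partition function} and the \emph{law} of the network are the total mass and the normalization of the measure $\prod_Tf_T\prod_id\nu_i$.
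\end{defn}

\begin{lemma}\label{lem:network}
Given a network with $m$ spins, replace the $i$th spin by a gadget $G_i$ whose port law is within a factor $e^{\pm\eta}$ of $\nu_i^{(k_i)}$. Identify the leaves assigned to this spin with distinct ports of $G_i$. Then the resulting graph $G$ has the following properties.
\begin{enumerate}[(i)]
\item It is bipartite, with maximum degree at most $\Delta$ and girth greater than $g$.
\item The ratio $\tilde Z_G/\prod_i\tilde Z_{G_i}$ is within a factor $e^{\pm m\eta}$ of the partition function of the network.
\item Up to a factor $e^{\pm2m\eta}$, the unused ports have the following law: sample the spins from the law of the network, and color each unused port of $G_i$ independently according to $(1+x_i)/q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each port gains at most one edge, and every new cycle contains a path between two leaves of a connector. This gives (i). Summing over the non-port vertices of $G_i$ leaves $\tilde Z_{G_i}$ times its port law. Replace this law by $\nu_i^{(k_i)}$ and sum over the vertices of the connectors. All terms are nonnegative, so (ii) and (iii) follow.
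\end{proof}

By~\eqref{eq:edge}, a path of even length $\ell$ has factor $1+\theta^\ell\ip{x}{x'}$. For $J\ge0$, the product of $\lfloor J\theta^{-\ell}\rfloor$ such factors converges uniformly to $e^{J\ip x{x'}}$ as $\ell\to\infty$. We may therefore allow the factors $e^{J\ip x{x'}}$ and $e^{J|x|^2}$ in networks, at the cost of an arbitrarily small multiplicative error.

\begin{lemma}\label{lem:ops}
Suppose $U_x$ and $U_y$ are realizable, and that $x$ and $y$ are similarly ordered. Let $\eps=\theta^\ell$ with $\ell>g$ even, and define $z\in\cX$ by $1+z\propto(1+\eps x)(1+\eps y)$. Then $U_{-\theta x}$ and $U_z$ are realizable.
\end{lemma}
\begin{proof}
For $U_{-\theta x}$, attach a pendant edge to each port, use the new vertices as ports, and exchange the two sides.

For $U_z$, take two spins $x',y'$ with laws $U_x,U_y$ and the factor $e^{J\ip{x'}{y'}}$. As $J\to\infty$ their law converges to the uniform law on the orbit of the pair $(x,y)$. Join the spins by $k$ paths of length $2\ell$, and use the midpoints as ports. The factors of these paths are constant on the orbit. Given $(x',y')$, the midpoints are independent with law proportional to $(1+\eps x')(1+\eps y')$.
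\end{proof}

We will need one further family of trees. Fix an even $\ell>g$ and put $\eps=\theta^\ell$. Let $R_1$ be a single vertex, regarded as both a leaf and a root. Obtain $R_{j+1}$ by joining the root of $R_j$ and a new leaf to a new root, using two paths of length $\ell$. Give every leaf the weight $1+x$ and sum out all vertices except the root. The resulting weight $\phi_j(x)\in\R^q$ at the root satisfies
\begin{equation}\label{eq:phi}
\phi_1=1+x,\qquad\phi_{j+1}=\big((1-\eps)\av{\phi_j}+\eps\phi_j\big)(1+\eps x).
\end{equation}
By induction, $\phi_j(x)=\sum_{i=0}^ja_{ji}x^i$, where $a_{jj}$ is a positive constant and the other coefficients are polynomials in $\av{x^2},\dots,\av{x^{j-1}}$. For $j\ge2$ the tree $R_j$ is a connector. When all its leaves are assigned to the spin $x$, its factor is $f_j(x)\bydef\av{\phi_j(x)}$.

\section{Long-range order beyond the tree threshold}\label{sec:LRO}

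This section contains the only use of the hypothesis $(\Delta-1)\theta>1$.

\begin{prop}\label{prop:LRO}
There is a realizable law $\nu\ne\delta_0$.
\end{prop}

We first find graphs whose leaves have an unbalanced color distribution. First moment calculations of this kind go back to~\cite{DFJ,MWW}; for the Potts model see~\cite{GSV}.

\begin{lemma}\label{lem:moment}
There are $\rho>0$ and bipartite graphs of maximum degree $\Delta$ and girth greater than $g$, with arbitrarily many left leaves, that have the following property. With probability at least $1/3$ under the Potts model, the empirical color distribution of the left leaves is at distance at least $\rho$ from uniform.
\end{lemma}
\begin{proof}
Choose a rational $\delta>0$ so small that $(1-\delta)(\Delta-1)(1+\theta)>\Delta$. On each side place $(1-\delta)n/\Delta$ vertices with $\Delta$ half-edges and $\delta n$ leaves. Match the $n$ left half-edges to the $n$ right half-edges uniformly at random.

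The \emph{profile} of a matching and a coloring is $(\alpha,\alpha',\beta,\beta',X)$. Here $\alpha$ and $\alpha'$ are the color distributions of the left vertices of degree $\Delta$ and of degree one, and $\beta,\beta'$ are their analogues on the right. The last entry $X$ is the distribution of ordered pairs of colors on edges. Its marginals are $\hat\alpha=(1-\delta)\alpha+\delta\alpha'$ and $\hat\beta=(1-\delta)\beta+\delta\beta'$. If $B=0$ we consider only those $X$ that vanish on the diagonal. Profiles range over a compact polytope.

Let $X^0=\kappa_\theta/q^2$. Write $D(\cdot\|\cdot)$ for relative entropy, and $D(\cdot)$ for relative entropy with respect to the uniform distribution. By Stirling's formula, the expected total weight of a profile is $A^n\exp(n\Psi+O(\log n))$, where $A$ does not depend on the profile and
\[
\Psi=D(\hat\alpha)+D(\hat\beta)-\frac{1-\delta}\Delta\big(D(\alpha)+D(\beta)\big)-\delta\big(D(\alpha')+D(\beta')\big)-D(X\|X^0).
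\]

We claim that no maximizer of $\Psi$ has both $\alpha'$ and $\beta'$ uniform. Take $v\in V$ with $|v|=1$, and set $X_{cc'}=X^0_{cc'}(1+s(v_c-v_{c'}))$. By~\eqref{eq:edge} we may take $\alpha=\alpha'=(1+s(1+\theta)v)/q$ and $\beta=\beta'=(1-s(1+\theta)v)/q$. This gives
\[
\Psi=s^2(1+\theta)\Big(\frac{(1-\delta)(\Delta-1)(1+\theta)}\Delta-1\Big)+O(s^3),
\]
so $\Psi^*\bydef\max\Psi>0$. On the other hand, $\Psi\le0$ if $\alpha,\alpha',\beta,\beta'$ are all uniform. Now suppose $\alpha'$ is uniform and $\alpha$ is not. Move $\alpha$ a fraction $s$ of the way toward uniform, and change $\alpha'$ so that $\hat\alpha$ is preserved. By convexity $D(\alpha)$ decreases by at least $sD(\alpha)$, while $D(\alpha')=O(s^2)$. Thus $\Psi$ increases for small $s$. The same argument applies on the right, and the claim follows.

Call a coloring \emph{balanced} if $\alpha'$ and $\beta'$ are both within distance $\rho$ of uniform. By compactness we can choose $\rho>0$ so that balanced colorings have $\Psi\le\Psi^*-2\rho$.

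Next we impose the girth condition. Fix a rational profile with $\Psi\ge\Psi^*-\rho$, and take $n$ such that it is attainable. Condition on a coloring with this profile, and on the pair of colors on the edge containing each half-edge. The half-edges are then divided into classes of linear size, and the matching is uniform within each class. The expected number of cycles of length at most $g$ is $O(1)$, so at least half of these matchings have $O(1)$ such cycles.

Given an edge on a short cycle, choose an edge of the same class that is at distance more than $g$ from it and lies on no short cycle. Exchanging their right endpoints destroys the cycle, creates no short cycle, and preserves the weight. After $O(1)$ exchanges the girth exceeds $g$, and each outcome arises from only $n^{O(1)}$ matchings.

Graphs of girth greater than $g$ therefore contribute at least $A^ne^{n(\Psi^*-\rho)}n^{-O(1)}$ to the expected partition function. Balanced colorings contribute at most $A^ne^{n(\Psi^*-2\rho)}n^{O(1)}$. Hence for some graph of girth greater than $g$, balanced colorings have probability $o(1)$. The lemma follows, after exchanging the sides if necessary.
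\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LRO}]
Take a graph $G$ from Lemma~\ref{lem:moment}. For a left leaf $v$ let $\xi_v=(q\ind_{\sigma_v=c}-1)_{c\in[q]}$. This is a vector of norm $\sqrt{q-1}$ in the Hilbert space $L^2(\mu_G;V)$. The average $\xi$ of these vectors has norm at least a constant $2\rho'>0$. Hence a constant fraction of the left leaves have inner product at least $\rho'$ with $\xi/\|\xi\|$. Call these leaves \emph{good}. The average of $\xi_v$ over any nonempty set of good leaves has norm at least $\rho'$.

Order the good leaves and fix $m$. Partition the laws on $[q]^m$ into finitely many classes of total variation diameter at most $1/m$. By Ramsey's theorem, if $G$ is large enough there are $2m$ good leaves all of whose increasing $m$-tuples have joint color law in the same class. Keep the first $m$ of them. For $j\le m$, any two increasing $j$-tuples of the kept leaves have laws within $1/m$ of each other, since each is an initial segment of one of the $m$-tuples.

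Let $m\to\infty$ along a subsequence on which these laws converge. We obtain an infinite sequence of colors whose law is unchanged by passing to subsequences. By the Ryll-Nardzewski form of de Finetti's theorem~\cite[Theorem~1.1]{Kallenberg}, such a sequence is a mixture of i.i.d.\ sequences. Thus there is a law $\nu_0$ on the closure of $\cX$ with $\nu_0^{(k)}\in\cP_k$ for all $k$. The lower bound on averages gives $\int|x|^2d\nu_0\ge\rho'^2$.

Finally, extend each port by a path of length two. This realizes the image of $\nu_0$ under $x\mapsto\theta^2x$, which has compact support in $\cX$.
\end{proof}

\section{Selecting phases}\label{sec:select}

We know nothing about the law in Proposition~\ref{prop:LRO} except that it is nontrivial. The goal of this section is to replace it by two laws that we understand.

\begin{prop}\label{prop:phases}
There are $h,y\in\cX$ with the following properties.
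\begin{enumerate}[(i)]
\item The vector $h$ has at least three distinct coordinates, and $U_h$ is realizable.
\item The vector $y$ is nonzero, and $(1-w)\delta_0+wU_y$ is realizable for every $w\in[0,1]$.
\end{enumerate}
\end{prop}

\subsection{Selecting an orbit}

For $a\in(0,\infty)^{q-1}$ define $\psi_a\bydef\sum_{j=2}^qa_j\log f_j$, with $f_j$ as in Section~\ref{sec:gadgets}. Note that $\psi_a(0)=0$. By Lemma~\ref{lem:network}, a realizable law remains realizable when it is reweighted by
\begin{equation}\label{eq:tilt}
\prod_{j=2}^qf_j^{\lfloor Ma_j\rfloor}=e^{M\psi_a+O(1)}.
\end{equation}

\begin{lemma}\label{lem:select}
Let $K\subset\cX$ be a compact union of orbits that contains a nonzero point. There is an $a$ such that the maximum of $\psi_a$ on $K$ is positive and is attained on exactly one orbit. If $0\notin K$, the same statement holds for $\psi_a(x)/|x|^2$.
\end{lemma}
\begin{proof}
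The function $f_j(x)$ is a positive multiple of $\av{x^j}$ plus a polynomial in the lower power sums. Hence $\Phi(x)=(\log f_j(x))_{j=2}^q$ determines $O(x)$. So does $\Phi(x)/|x|^2$ for $x\neq0$, because its first coordinate $\log(1+\eps^2|x|^2)/|x|^2$ determines $|x|$.

The convex function $a\mapsto\max_{x\in K}a\cdot\Phi(x)$ is differentiable almost everywhere. At a point of differentiability, $\Phi(x)$ equals the gradient for every maximizer $x$, so the maximizers form one orbit. The maximum is positive on the open set where $a_2$ is sufficiently large compared with the other $a_j$. The same argument applies to $\Phi(x)/|x|^2$.
\end{proof}

Apply the lemma to the support of the law in Proposition~\ref{prop:LRO}, and let $M\to\infty$ in~\eqref{eq:tilt}. We conclude that
\begin{equation}\label{eq:orbit}
U_x\text{ is realizable for some }x\ne0.
\end{equation}

\subsection{First-order transitions}

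The next lemma is a version of Landau's principle that a cubic term forces a mean-field transition to be of first order.

\begin{lemma}\label{lem:coexist}
Suppose a network with spins $x_1,\dots,x_m$ has an exchangeable law. Let $S=\frac1m\sum_ix_i$, and let $\Lambda(t)=\log\E e^{\ip tS}$ for $t\in V$. Suppose that the cubic term in the Taylor expansion of $\Lambda$ at $0$ does not vanish identically. Then
\begin{equation}\label{eq:gamma}
\gamma\bydef\sup_{t\ne0}\frac{\Lambda(t)}{|t|^2}>\lim_{t\to0}\frac{\Lambda(t)}{|t|^2}.
\end{equation}
Moreover, there is $t_*\ne0$ attaining the supremum such that, with $y=2\gamma t_*$, the law $(1-w)\delta_0+wU_y$ is realizable for all $w\in[0,1]$.
\end{lemma}
\begin{proof}
By symmetry and irreducibility, $S$ has mean zero and scalar covariance. So the limit in~\eqref{eq:gamma} exists. The cubic term is odd, hence positive in some direction, and this gives the strict inequality. Since $\Lambda$ grows at most linearly, the set $K_0$ of maximizers is nonempty and compact. Choose $r>0$ and $\gamma'\in(0,\gamma)$ such that $\Lambda(t)\le\gamma'|t|^2$ for $|t|\le2r$.

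Take $N$ copies of the network, with averages $S_1,\dots,S_N$. For $b>0$ add the factor
\[
\exp\Big(\frac{|S_1+\dots+S_N|^2}{4bN}\Big)\ \propto\ \int_V\exp\Big(\sum_{i=1}^N\ip t{S_i}-bN|t|^2\Big)dt.
\]
It is a product of allowed factors. In the resulting representation, $t$ has law $\pi_{N,b}$ with density proportional to $\exp(N(\Lambda(t)-b|t|^2))$. Given $t$, the copies are independent, and by exchangeability each spin has mean $\nabla\Lambda(t)$. Taking one port from each of $k\le N$ copies shows that the law of $\nabla\Lambda(t)$, call it $\nu_{N,b}$, satisfies $\nu_{N,b}^{(k)}\in\cP_k$. These laws are supported in a fixed compact subset of $\cX$, so all their limits as $N\to\infty$ are realizable.

By Laplace's method, $\pi_{N,b}(|t|\le r)$ tends to one if $b>\gamma$ and to zero if $\gamma'<b<\gamma$. By continuity there are $b_N\to\gamma$ for which this probability is $1/2$. The laws $\pi_{N,b_N}$ are tight and concentrate near $\{0\}\cup K_0$. Along a subsequence they therefore converge to $\frac12\delta_0+\frac12\pi$, where $\pi$ is supported on $K_0$. On $K_0$ we have $\nabla\Lambda(t)=2\gamma t$. Let $\nu$ be the image of $\pi$ under this map. Replacing $b_N$ by $b_N+4\gamma^2u/N$ shows that the law proportional to
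\[
\delta_0+e^{-u|x|^2}\nu(dx)
\]
is realizable for every $u\ge0$.

Apply Lemma~\ref{lem:select} to the support of $\nu$. It gives an $a$ such that $\psi_a(x)/|x|^2$ attains its maximum $\lambda>0$ there on a single orbit $O(y)$. Reweighting by~\eqref{eq:tilt} realizes the law proportional to
\[
\delta_0+e^{M\psi_a(x)-u|x|^2+O(1)}\nu(dx).
\]
As $M\to\infty$ with $u/M$ fixed, the mass of the second term tends to infinity if $u/M<\lambda$ and to zero if $u/M>\lambda$. Given $w\in(0,1)$, we can thus choose $u_M$ with $u_M/M\to\lambda$ so that this mass is $w/(1-w)$. The second term then concentrates on the maximizers of $\psi_a(x)-\lambda|x|^2$, which form $O(y)$. By symmetry the limit is $(1-w)\delta_0+wU_y$. The cases $w=0,1$ follow by taking limits.
\end{proof}

\subsection{Phases with three values}

Call a nonzero $x\in V$ \emph{evenly split} if all its coordinates have the same absolute value. Such vectors exist only for even $q$. They need separate treatment because $O(x)=-O(x)$ and the operations of Lemma~\ref{lem:ops} produce nothing new from them.

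\begin{lemma}\label{lem:uneven}
There is a nonzero $x$ that is not evenly split and for which $U_x$ is realizable.
\end{lemma}
\begin{proof}
We may assume that the vector $x$ in~\eqref{eq:orbit} is evenly split. Let $\Lambda_0(t)=\log\int e^{\ip t{x'}}dU_x(x')$ and $p(t)=\nabla\Lambda_0(t)$. The function $\Lambda_0$ is even, so $\Lambda_0(t)=s|t|^2/2+O(|t|^4)$ for some $s>0$.

Take three spins with law $U_x$, and join them to one left vertex by paths of even length $\ell>g$. With $\eps=\theta^\ell$, the factor of this connector is $\av{(1+\eps x_1)(1+\eps x_2)(1+\eps x_3)}$. It is affine in each spin, so the function $\Lambda$ of Lemma~\ref{lem:coexist} satisfies
\[
\Lambda(3t)=3\Lambda_0(t)+\log\big(1+3\eps^2|p(t)|^2+\eps^3\av{p(t)^3}\big).
\]
The quadratic term on the right is $(3s/2+3\eps^2s^2)|t|^2$. The cubic term is $\eps^3s^3\av{t^3}$, which is not identically zero since $q\ge3$. Hence Lemma~\ref{lem:coexist} applies.

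Suppose $t$ is evenly split. Then $p(t)$ is fixed by every permutation that fixes $t$, so it is a multiple of $t$, and $\av{p(t)^3}=0$. For $x'$ with law $U_x$, the variable $\ip t{x'}$ is a multiple of the variable $Y$ of Lemma~\ref{lem:hyper} with $k=q/2$. That lemma gives $|p(t)|\le s|t|$, and integrating gives $\Lambda_0(t)\le s|t|^2/2$. Since $\log(1+z)\le z$, it follows that $\Lambda(3t)$ is at most its quadratic term.

By~\eqref{eq:gamma}, the maximizer $t_*$ is therefore not evenly split. Taking $w=1$ in Lemma~\ref{lem:coexist} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phases}]
Let $x$ be given by Lemma~\ref{lem:uneven}. If $x$ has three distinct coordinates, set $h=x$. Otherwise $x$ takes two values, the larger on a set of $k\ne q/2$ colors. Permute $-\theta x$ to obtain a vector $x'$ similarly ordered with $x$. Then $x'$ takes its larger value on a set of $q-k$ colors. The two sets are strictly nested, so $(1+\eps x)(1+\eps x')$ takes three values. Lemma~\ref{lem:ops} now gives (i).

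For (ii) we find a realizable $U_z$ with $\av{z^3}\ne0$. If $\av{h^3}\ne0$, take $z=h$. Otherwise use Lemma~\ref{lem:ops} to take $1+z\propto(1+\eps h)^2$. Then $z$ is a positive multiple of $2h+\eps(h^2-|h|^2)$, whose cube has average
\[
12\eps\big(\av{h^4}-|h|^4\big)+O(\eps^2).
\]
Since $h$ takes three values, $h^2$ is not constant, and this expression is positive for small $\eps$.

As $\av{z^3}\ne0$, the third moment tensor of $U_z$ is nonzero. Lemma~\ref{lem:coexist}, applied to a single spin with law $U_z$, gives (ii).
\end{proof}

\section{A repulsive connector}\label{sec:repel}

Fix $h$ and $y$ from Proposition~\ref{prop:phases}. Let $A(h)$ be the set of $x\in O(y)$ that maximize $\ip hx$. It is a single orbit of the stabilizer of $h$. The maximum is positive, because $O(y)$ spans $V$ and has mean zero.

\begin{prop}\label{prop:repel}
There is a connector with two distinguished leaves that has the following property. Let $f(x,x';h)$ be its factor when these leaves are assigned $x$ and $x'$ and all other leaves are assigned $h$. Then
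\begin{equation}\label{eq:repel}
f(x,x';h)\,f(0,0;h)<f(x,0;h)\,f(0,x';h)\qquad\text{for all }x,x'\in A(h).
\end{equation}
\end{prop}

We begin with the linear algebra. Let $W\subset V$ be the space of vectors that are constant on the level sets of $h$. By Proposition~\ref{prop:phases}(i), $\dim W\ge2$. For $1\le j\le q$ define
\[
v_j\bydef\phi_j(h)/\av{\phi_j(h)}-1,
\]
with $\phi_j$ as in~\eqref{eq:phi}. The vectors $1,\phi_1(h),\dots,\phi_q(h)$ span the polynomials in $h$ of degree at most $q$. Hence $v_1,\dots,v_q$ span $W$.

For $u\in W$ and $s\in\{1,-1\}$ define linear maps on $V$ by
\begin{equation}\label{eq:L}
L_uz\bydef uz-\av{uz},\qquad D_{u,s}z\bydef z+sL_uz-\ip uzu.
\end{equation}
Call $(u,s)$ \emph{available} if $u=\theta^\ell v_j$ and $s=(-1)^\ell$ for some $j$ and some $\ell>g$.

\begin{lemma}\label{lem:group}
There is a finite product $D$ of maps $D_{u,s}$, with each $(u,s)$ available, such that $\ip{Dx}{x'}<0$ for all $x,x'\in A(h)$.
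\end{lemma}
\begin{proof}
Let $\cG$ be the closure of the set of such products. Since $A(h)$ is finite, it suffices to find an element of $\cG$ with the stated property.

Fix $t>0$ and $j$, and raise $D_{\theta^\ell v_j,(-1)^\ell}$ to the power $\lfloor t\theta^{-\ell}\rfloor$. As $\ell\to\infty$ through even or odd values, this converges to $e^{tL_{v_j}}$ or $e^{-tL_{v_j}}$ respectively. By the Lie product and commutator formulas, $\cG$ contains $e^L$ for every $L$ in the Lie algebra generated by $\{L_u:u\in W\}$.

From~\eqref{eq:L} we have $L_uL_vz=uvz-\ip vzu-\av{uvz}$. Consequently
\begin{equation}\label{eq:comm}
(L_uL_v-L_vL_u)z=\ip uzv-\ip vzu.
\end{equation}
These maps span the skew-symmetric maps of $W$, extended by zero on $W^\perp$. Thus $\cG$ contains every rotation of $W$, extended by the identity on $W^\perp$. As $\dim W\ge2$, these rotations act transitively on each sphere in $W$.

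Each $L_u$ is symmetric and preserves $W$, so it also preserves $W^\perp$. By~\eqref{eq:comm} the restrictions of the $L_u$ to $W$ do not all commute. Hence some $L_u$ has unit eigenvectors $e,e'\in W$ with eigenvalues $\lambda<\lambda'$. Let $R$ be a rotation of $W$ with $Re=e'$. Then $e^{tL_u}Re^{-tL_u}\in\cG$ is the identity on $W^\perp$ and sends $e$ to $e^{t(\lambda'-\lambda)}e'$.

All $x\in A(h)$ have the same orthogonal projection $y_0$ onto $W$, since they form one orbit of the stabilizer of $h$. Also $y_0\ne0$, because $\ip h{y_0}=\ip hx>0$. Composing the previous map with rotations on both sides, we obtain $D_t\in\cG$ that is the identity on $W^\perp$ and sends $y_0$ to $-e^{t(\lambda'-\lambda)}y_0$. For $x,x'\in A(h)$,
\[
\ip{D_tx}{x'}\le-e^{t(\lambda'-\lambda)}|y_0|^2+|y|^2,
\]
which is negative when $t$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:repel}]
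Write the product in Lemma~\ref{lem:group} as $D=D_{u_k,s_k}\cdots D_{u_1,s_1}$. Join the two distinguished leaves by a path through marked vertices $w_1,\dots,w_k$, where $w_i$ is on the left if $s_i=1$ and on the right if $s_i=-1$. The marked vertices divide the path into long segments, of lengths $\ell_0,\dots,\ell_k$ with the required parities. Put $\delta_i=\theta^{\ell_i}$.

If $u_i=\theta^\ell v_j$ and $s_i=(-1)^\ell$, join $w_i$ to the root of a copy of $R_j$ by a path of length $\ell$. This respects the bipartition. By~\eqref{eq:edge}, the branch gives $w_i$ a weight proportional to $1+s_iu_i$.

Now sum out the vertices of the main path in order, starting from the leaf assigned $x$. Write the accumulated weight at $w_i$, including its branch, as a positive multiple of $1+s_iz_i$ with $z_i\in V$. For $s=\pm1$,
\[
(1+sz)(1+su)=1+\ip uz+s\,(z+u+sL_uz).
\]
Together with~\eqref{eq:edge}, this gives
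\[
z_0=x,\qquad z_i=\Phi_i(\delta_{i-1}z_{i-1}),\qquad \Phi_i(z)\bydef\frac{z+u_i+s_iL_{u_i}z}{1+\ip{u_i}z}.
\]
The derivative of $\Phi_i$ at $0$ is $D_{u_i,s_i}$. The $z_i$ are bounded, so as all the $\ell_i$ tend to infinity,
\[
z_k(x)-z_k(0)=\delta_0\cdots\delta_{k-1}\big(Dx+o(1)\big).
\]

Finally, $f(x,x';h)=C(x)\big(1+\delta_k\ip{z_k(x)}{x'}\big)$ with $C(x)>0$. The ratio of the left side of~\eqref{eq:repel} to the right side is therefore
\[
\frac{1+\delta_k\ip{z_k(x)}{x'}}{1+\delta_k\ip{z_k(0)}{x'}}.
\]
Since $\ip{Dx}{x'}<0$, this is less than one once the $\ell_i$ are large.
\end{proof}

\section{Hardness on bipartite graphs}\label{sec:reduction}

We use the following standard result: for some $\eps_0>0$, it is NP-hard to approximate the independence number $\alpha(H)$ of a $3$-regular graph $H$ to within a factor $1+\eps_0$; see, e.g.,~\cite{CC}.

\begin{proof}[Proof of Theorem~\ref{thm:main}, counting]
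Let $H$ be $3$-regular with $n$ vertices. For each vertex $v$ take a spin $h_v$ with law $U_h$ and a spin $x_v$ with law $(1-w)\delta_0+wU_y$. Write $n_v=\ind_{x_v\ne0}$. With $f$ from Proposition~\ref{prop:repel}, define for each edge $uv$
\[
F_{uv}\bydef\log f(x_u,x_v;h_u)+\log f(x_v,x_u;h_v).
\]
For a positive integer $M$ and $J>0$, consider the network with total factor
\[
\exp\Big(J\sum_v\ip{h_v}{x_v}+\sum_{uv\in E(H)}\big(J\ip{h_u}{h_v}+MF_{uv}\big)\Big).
\]
We will choose $M$, then $J$, then $w$, all independently of $H$.

Call a vertex $v$ \emph{aligned} if $x_v\in A(h_v)\cup\{0\}$. Call an edge $uv$ \emph{good} if $u$ and $v$ are aligned and $h_u=h_v$. The function $f$ is invariant under simultaneous permutations of its arguments, and $A(h)$ is one orbit of the stabilizer of $h$. By~\eqref{eq:repel} there are thus constants $c_0,c_1$ and $c_2>0$ such that, on every good edge,
\begin{equation}\label{eq:good}
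F_{uv}\le c_0+c_1(n_u+n_v)-c_2n_un_v,
\end{equation}
with equality if $n_un_v=0$. On any other edge, \eqref{eq:good} fails by at most a constant $C$.

Let $a=\max_{x\in O(y)}\ip hx$. Choose $w$ so that each point of $O(y)$ has $\exp(Mc_2-3Mc_1-Ja)$ times the mass of $0$. Up to an additive constant multiple of $n$, the logarithm of the weight of a configuration is then
\begin{multline*}
\mathcal E\bydef Mc_2\sum_vn_v+M\sum_{uv}\big(F_{uv}-c_0-c_1(n_u+n_v)\big)\\
-J\sum_v\big(an_v-\ip{h_v}{x_v}\big)-J\sum_{uv}\big(|h|^2-\ip{h_u}{h_v}\big).
\end{multline*}
The summands in the last two sums are nonnegative. Since orbits are finite, they are at least a constant $c_3>0$ at each vertex that is not aligned and at each edge with $h_u\ne h_v$. Each such vertex or edge accounts for at most three edges that are not good. Taking $J\ge3CM/c_3$, we obtain from~\eqref{eq:good} that
\[
\mathcal E\le Mc_2\Big(\sum_vn_v-\sum_{uv}n_un_v\Big)\le Mc_2\,\alpha(H).
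\]
Equality holds when $h_v=h$ for all $v$, the spins $x_v$ lie in $A(h)$ on a maximum independent set, and $x_v=0$ elsewhere.

Approximate each factor involving $J$ by paths, to within $e^{\pm1}$, and apply Lemma~\ref{lem:network} with $\eta=1$. Each spin uses a bounded number of ports, so two fixed gadgets suffice for all $H$. The resulting graph $G$ lies in the required class, has $O(n)$ vertices, and can be constructed in polynomial time.

The network has at most $(q!\,(q!+1))^n$ configurations. Hence there are a constant $c_4$, independent of $H$, and a constant $C_0$ depending only on $q$, such that
\[
\big|\log Z_G-c_4n-Mc_2\,\alpha(H)\big|\le C_0n.
\]
Since $\alpha(H)\ge n/4$, we can fix $M$ so large that an $n$-relative approximation to $Z_G$ determines $\alpha(H)$ to within a factor $1+\eps_0$. Only fixed rational approximations to $c_2$ and $c_4$ are needed for this. As $|V(G)|=O(n)$, the first assertion of the theorem follows. An FPRAS would therefore give $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$.
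\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, sampling]
The class of graphs is closed under deleting edges. For $e=uv$, the ratio $Z_G/Z_{G-e}$ is the expectation of $B^{\ind\{\sigma_u=\sigma_v\}}$ under $\mu_{G-e}$. If $B>0$ it is at least $B$.

If $B=0$ it is at least $1/2$. To see this, suppose $\sigma_u=\sigma_v=c$, and exchange the colors $c$ and $c+1$ (mod $q$) on the component of $u$ in the subgraph that these colors induce. This component does not contain $v$, because $u$ and $v$ are on opposite sides. We obtain an injection into the colorings with $\sigma_u\ne\sigma_v$.

An efficient sampling scheme would thus estimate each ratio to any inverse polynomial relative error. Multiplying the ratios along a sequence of edge deletions would give an FPRAS.
\end{proof}

\section{Hardness on $\Z^d$}\label{sec:lattice}

Throughout this section $D=d-1$ and $\theta^2>p_c(\Z^D)$. Since $\theta^2\le1/4$, we have $D\ge3$. We will simulate each vertex of a hard instance by a long box in the ordered phase of the ferromagnetic Potts model.

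Subdivide every edge of a box $R\subset\Z^D$ once. By~\eqref{eq:edge}, summing out the new vertices leaves the edge weight $1+\theta^2(q\ind_{c=c'}-1)$. This is a ferromagnetic Potts model on $R$. By the Edwards--Sokal coupling, it is obtained by coloring the clusters of the free random cluster measure $\varphi_R$ independently and uniformly. The edge parameter $p$ of $\varphi_R$ satisfies
\[
\frac p{p+q(1-p)}=\theta^2.
\]
We use the following standard facts. For (a)--(c) see~\cite[Chapters~3--5]{GrimmettRC}, and for (d) see~\cite{Pisztora} and~\cite[Section~7.4]{GrimmettP}.
\begin{enumerate}[(a)]
\item The measure $\varphi_R$ stochastically dominates Bernoulli percolation with parameter $\theta^2$. It also dominates the product of the free measures on any disjoint sub-boxes.
\item The measures $\varphi_R$ increase stochastically to a translation-invariant measure $\varphi$ as $R\uparrow\Z^D$.
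\item Under $\varphi$ there is almost surely at most one infinite cluster.
\item Consider supercritical Bernoulli percolation in a cube of side $n$. With probability $1-e^{-\Omega(n)}$ there is a cluster joining all faces, and no other cluster has diameter at least $n/10$.
\end{enumerate}
By (a) and (b), $\zeta\bydef\varphi(0\leftrightarrow\infty)$ is positive. Define the \emph{ideal law} on $[q]^k$ as follows. Choose a uniform \emph{phase} in $[q]$. Each coordinate independently copies the phase with probability $\zeta$, and is otherwise uniform.

\begin{lemma}\label{lem:box}
Fix $k$ and $\eta>0$, and let $n$ be large. Let $R$ be a box with side lengths between $2n$ and $n^3$. Let $z_1,\dots,z_k\in R$ be at distance at least $n$ from each other and from the boundary of $R$. Then the joint law of their colors is within total variation distance $\eta$ of the ideal law.
\end{lemma}
\begin{proof}
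Let $\eta'>0$ be small, and write $Q_r(z)$ for the cube of radius $r$ about $z$. Apply (d) to all cubes of side $n$ in $R$. With probability $1-o(1)$, Bernoulli percolation with parameter $\theta^2$ has only one cluster in $R$ of diameter at least $n/2$. For a large fixed $r$, each $Q_r(z_i)$ meets such a cluster with probability at least $1-\eta'$. By (a), with $\varphi_R$-probability at least $1-k\eta'-o(1)$, every two of the cubes $Q_r(z_i)$ are joined by an open path.

For $s>r$, let $E_i$ be the event that the configuration restricted to $Q_s(z_i)$ has at most one cluster joining $Q_r(z_i)$ to $\partial Q_s(z_i)$. Let $C_i$ be the event $z_i\leftrightarrow\partial Q_s(z_i)$. By (c) we can fix $s$ so that $\varphi(E_i)\ge1-\eta'$ and $|\varphi(C_i)-\zeta|\le\eta'$.

As $n\to\infty$, the restrictions of $\varphi_R$ to the cubes $Q_s(z_i)$ converge to independent copies of the restriction of $\varphi$. Indeed, $\varphi_R$ dominates the product of the free measures on the cubes $Q_{n/3}(z_i)$, and its edge marginals are at most those of $\varphi$. Under a monotone coupling with this product, the expected number of disagreements in $\bigcup_iQ_s(z_i)$ tends to zero by (b).

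Suppose that all the $E_i$ occur and that the cubes $Q_r(z_i)$ are pairwise joined. Then the $z_i$ for which $C_i$ occurs lie in one cluster. Each remaining $z_i$ lies in a cluster that contains no other $z_j$. The lemma follows by taking $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $\theta_0=\zeta^2\theta^3$, and let $B_0\in(0,1)$ correspond to $\theta_0$ under~\eqref{eq:theta}. Choose $\Delta$ with $(\Delta-1)\theta_0>1$. Write $\tilde Z^0_G$ for the partition function with edge weight $\kappa_{\theta_0}$. By Theorem~\ref{thm:main} there is $c>0$ such that it is NP-hard to compute a $cn$-relative approximation to $\tilde Z_G^0$ for $n$-vertex bipartite graphs $G$ of maximum degree $\Delta$.

Given such a $G$, number the vertices on each side starting from one. For a left vertex $i$ define
\[
R_i\bydef\{z\in\Z^D:|z_1-4ni|\le n,\ 0\le z_2\le4n(n+1),\ |z_l|\le n\text{ for }l\ge3\}.
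\]
For a right vertex $j$ define $R'_j$ in the same way, with the first two coordinates exchanged. Let $z_{ij}=(4ni,4nj,0,\dots,0)\in R_i\cap R'_j$.

Embed the boxes $R_i$ in $\Z^d$ by $z\mapsto(2z,0)$ and the boxes $R'_j$ by $z\mapsto(2z,3)$. Include the midpoints of all their edges. The subgraph $G_0$ of $\Z^d$ induced by these points is a disjoint union of subdivided boxes. Next add the points $(2z_{ij},1)$ and $(2z_{ij},2)$ for each edge $ij$ of $G$. The induced subgraph $G_1$ consists of $G_0$ together with one path of length three for each edge of $G$. Both graphs have $O(n^{d+1})$ vertices.

By~\eqref{eq:edge}, a path of length three has weight $\kappa_{\theta^3}$, which takes values in $[1/2,2]$. Thus $\tilde Z_{G_1}/\tilde Z_{G_0}$ is the expectation under $\mu_{G_0}$ of the product of these weights. Each box contains at most $\Delta$ endpoints of paths. One box at a time, replace the law of these endpoints by the ideal law. By Lemma~\ref{lem:box}, each replacement changes the expectation by a factor $1+O(4^\Delta\eta)$.

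After all the replacements, condition on the phases of the boxes. The weights of the paths are then independent, and a path between boxes with phases $a$ and $a'$ has expected weight $\kappa_{\theta_0}(a,a')$. The final expectation is therefore $\tilde Z^0_G$. For small fixed $\eta$ and large $n$ we obtain
\[
\big|\log\tilde Z_{G_1}-\log\tilde Z_{G_0}-\log\tilde Z^0_G\big|\le cn/2.
\]
Since $|V(G_1)|^{1/(d+2)}=o(n)$, approximations to $Z_{G_0}$ and $Z_{G_1}$ of the stated accuracy yield a $cn$-relative approximation to $\tilde Z^0_G$.
\end{proof}

\section{Conclusions}

We have shown that, for $q\ge3$, restricting the antiferromagnetic Potts model to bipartite graphs does not remove its hardness beyond the tree threshold. Apart from Section~\ref{sec:LRO}, the proof needs only some family of gadgets with long-range order. It does not apply to $q=2$, where $V$ is one-dimensional and there are no rotations, and it gives no lower bound for \#BIS or for the ferromagnetic Potts model. We close with some questions.

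\begin{enumerate}
\item What is the complexity of approximately counting $q$-colorings of bipartite graphs when $q=\Delta$? The tree has several Gibbs measures in this case, but $(\Delta-1)\theta=1$ and Lemma~\ref{lem:moment} does not apply.
\item Can the order $q^2$ of the dimension in Theorem~\ref{thm:lattice} be reduced to order $q$? Is it NP-hard to approximately count $3$-colorings of subgraphs of $\Z^3$?
\item The regions in Theorem~\ref{thm:lattice} are highly irregular. Does the antiferromagnetic model have efficient algorithms on tori at all temperatures, as the large-$q$ ferromagnet does~\cite{BCHPT}?
\item For which other spin systems do the linear maps induced by paths with fields reverse a signal? An answer would bear on the classification of approximate counting of graph homomorphisms.
\end{enumerate}

\appendix

\section{An inequality for the hypergeometric distribution}

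\begin{lemma}\label{lem:hyper}
Let $k\ge2$, and let $Y$ take the value $2j-k$ with probability $\binom kj^2/\binom{2k}k$ for $0\le j\le k$. Then $F_k(t)\bydef\E e^{tY}$ satisfies $F_k'(t)\le t\,\E[Y^2]\,F_k(t)$ for all $t\ge0$.
\end{lemma}
\begin{proof}
The Legendre polynomials satisfy $P_k(x)=2^{-k}\sum_j\binom kj^2(x+1)^j(x-1)^{k-j}$. Hence $F_k(t)=(\sinh t)^k\hat P_k(\coth t)$, where $\hat P_k$ is the monic multiple of $P_k$. The identity $(x^2-1)P_k'=k(xP_k-P_{k-1})$ and the three-term recurrence become
\[
F_k'=\frac{k^2}{2k-1}(\sinh t)F_{k-1},\qquad F_k=(\cosh t)F_{k-1}-\frac{(k-1)^2}{4(k-1)^2-1}(\sinh t)^2F_{k-2}.
\]
In particular $\E[Y^2]=k^2/(2k-1)\ge k/2$. Since $|Y|\le k$, the lemma holds for $t\ge2$. For $0<t\le2$ we must show that $r_k\bydef F_k/F_{k-1}$ is at least $(\sinh t)/t$.

For $k=2$ this is the inequality $(2+\cosh2t)/3\ge(\sinh2t)/(2t)$, which holds term by term as an inequality of power series. For $k\ge3$, induction and the recurrence give
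\[
r_k\ge\cosh t-\tfrac4{15}\,t\sinh t.
\]
It remains to check that $(t\coth t-1)/t^2\ge4/15$ on $(0,2]$. The left side equals $\sum_{j\ge1}2/(t^2+\pi^2j^2)$, so it is decreasing in $t$. Its value at $t=2$ is $0.2686\ldots$, which exceeds $4/15$.
\end{proof}

\end{document}
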